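\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ch}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title[Almost prime number theorems]{Almost prime number theorems for sequences of polynomial word growth}
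\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every totally ergodic sequence of polynomial word growth has the expected average on the products of exactly $\kappa$ primes, for each $\kappa\ge2$, and on the sums of two squares, outside a set of scales of logarithmic density zero. We assume no algebraic structure and no rate of equidistribution. If the sequence comes from a distal system or has singular spectrum, then no scales need to be excluded. In particular, every uniquely ergodic H\"older skew product of the torus satisfies a semiprime number theorem. At the primes themselves we obtain an upper bound of the right order.
\end{abstract}
\maketitle

\section{Introduction}

A theorem of Vinogradov says that
\[
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}F(p\alpha)=\int_\T F
\]
when $\alpha$ is irrational and $F$ is continuous on $\T=\R/\Z$. Green and Tao \cite{GT12} extended this from rotations to totally ergodic nilsystems. Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR} proved the corresponding statement for every orbit of a uniquely ergodic skew product
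\begin{equation}\label{skew}
T(x,y)=(x+\alpha,\ y+\varphi(x))
\end{equation}
with $\varphi$ real analytic of mean zero. They also showed that it can fail when $\varphi$ is only continuous. In an arbitrary measure preserving system, averages along the primes converge at almost every point \cite{Bou}, but individual orbits are much harder to understand. The best known open case is the following.

\begin{conj}[Margulis, Shah; see \cite{FKR}]
Every non-periodic horocycle orbit on a hyperbolic surface of finite area is equidistributed at prime times.
\end{conj}

Sarnak has proposed the general problem of deciding which systems satisfy such a prime number theorem; see the introduction of \cite{FKR}. We study the version for the set $\cP_\kappa$ of products of exactly $\kappa$ primes, which is considered in \cite{FKL} and \cite{FKR}.

\begin{prob}\label{problem}
Let $\kappa\ge2$. Which conditions on a dynamical system force its orbits to be equidistributed at the times in $\cP_\kappa$?
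\end{prob}

Earlier work treats particular families. Sarnak and Ubis \cite{SU} showed that non-periodic horocycle orbits on the modular surface do not concentrate at prime times, and are dense at times with at most ten prime factors. Results of these two kinds were extended in \cite{Str} and \cite{McA}, and \cite{KR} obtains density at prime times on non-compact surfaces under the Hardy--Littlewood conjecture. Almost prime number theorems for certain Toeplitz subshifts are proved in \cite{FKL}, which also reports work on some smooth skew products. The closest result to ours is that of Forni, Kanigowski and Radziwi\l\l\ \cite{FKR}, who proved equidistribution along $\cP_2$ for horocycle flows on compact arithmetic surfaces and on the modular surface. Their method needs quantitative bounds for the correlations of $f(T^{qm}x)$ with $f(T^{rm}x)$ for large primes $q,r$, and they get these from an effective form of Ratner's theorem.

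We show that a polynomial bound on the number of words can take the place of such bounds.

\begin{defn}
Let $b\colon\N\to[-1,1]$. Its \emph{words} of length $k$ are the vectors $(b(n+1),\dots,b(n+k))$. We say that $b$ has \emph{polynomial word growth}, with exponent $A$, if for each $k$ there are $O(k^A)$ words of length $k$ such that every word of length $k$ is within $1/k$ of one of them in the supremum norm.

Extend $b$ by zero and regard it as a point of $\Omega=[-1,1]^\Z$, with the shift $T$. We say that $b$ is \emph{totally ergodic} if it is generic for a measure $\mu$ which is ergodic for every positive power of $T$. We then write $\bar b=\int x(0)\,d\mu(x)$ for its mean.
\end{defn}

Throughout, $\cN$ denotes either $\cP_\kappa$ with $\kappa\ge2$, or the set of sums of two squares. We write $b_\cN(X)$ for the average of $b$ over $\cN\cap[1,X]$. Our main results are the following two theorems.

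\begin{thm}\label{main}
Let $b$ be totally ergodic with polynomial word growth. If $\omega=\omega(N)\to\infty$, then
\[
\lim_{N\to\infty}\frac1{\log\omega}\int_N^{\omega N}\big|b_\cN(X)-\bar b\big|\,\frac{dX}X=0 .
\]
In particular $b_\cN(N)\to\bar b$ along a set of $N$ of logarithmic density one.
\end{thm}

\begin{thm}\label{allN}
Let $b$ be totally ergodic with polynomial word growth. Suppose that $(\Omega,\mu,T)$ is measurably distal, or that the spectral measure of the function $x(0)$ is singular. Then
\[
\lim_{N\to\infty}b_\cN(N)=\bar b .
\]
\end{thm}

Part of the argument also applies to the primes, where it gives a general form of the non-concentration theorem of \cite{SU}.

\begin{thm}\label{primes}
Let $b$ be totally ergodic with polynomial word growth of exponent $A$. Then
\[
\limsup_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}b(p)^2\le C_A\int x(0)^2\,d\mu(x),
\]
where $C_A$ depends only on $A$.
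\end{thm}

\begin{rem}
Zero entropy would not be enough for these theorems. The set $\cN$ has Banach density zero, so its indicator has zero topological entropy and is totally ergodic with mean zero. We do not know how to remove the exceptional scales from Theorem \ref{main} in general. Thus for the arithmetic horocycle flows of \cite{FKR} and $\kappa=2$, their conclusion is stronger than ours.
\end{rem}

Here are two applications. The first settles Problem \ref{problem} for skew products with any H\"older regularity.

\begin{thm}\label{skewthm}
Let $\varphi\colon\T\to\T$ be H\"older continuous, of any degree, and suppose that the map \eqref{skew} is uniquely ergodic. Then for every $z\in\T^2$ the points $T^nz$, $n\in\cN\cap[1,N]$, become equidistributed as $N\to\infty$.
\end{thm}
\begin{proof}
Let $f\colon\T^2\to[-1,1]$ be Lipschitz and put $b(n)=f(T^nz)$. If $\gamma$ is the H\"older exponent, points at distance $\eta$ stay within $O(k\eta^\gamma)$ for $k$ steps. So $b$ has polynomial word growth. Since $T$ is ergodic and commutes with vertical rotations, each eigenfunction has the form $\psi(x)e^{2\pi ijy}$. If its eigenvalue is a root of unity, then a power of it is constant. This forces $j=0$, and then $\psi$ is constant because $\alpha$ is irrational. Hence $T$ is totally ergodic. It is distal, and so are its factors, so Theorem \ref{allN} applies.
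\end{proof}

\begin{thm}\label{flows}
Let $(u_t)$ be an $\mathrm{Ad}$-unipotent flow on a quotient of a connected Lie group by a lattice, or a smooth time change of the horocycle flow of a compact hyperbolic surface. Let $z$ be any point, and let $\mu_z$ be the measure for which its orbit is equidistributed. Suppose that $u_1$ is ergodic for $\mu_z$. Then the points $u_nz$, $n\in\cN\cap[1,N]$, become equidistributed for $\mu_z$ along a set of $N$ of logarithmic density one. In particular $\{u_nz:n\in\cN\}$ is dense in the support of $\mu_z$. Moreover, every limiting distribution of the points $u_pz$, $p\le N$, is a probability measure with bounded density with respect to $\mu_z$.
\end{thm}
\begin{proof}
The measure $\mu_z$ exists by \cite{Rat} in the first case and by \cite{Fur} in the second, where $u_1$ is always ergodic by \cite{Mar}. Any limiting distribution $\lambda$ of $(u_nz)_{n\le N}$ is $u_1$-invariant and satisfies $\int_0^1u_t\lambda\,dt=\mu_z$. Ergodic measures are extreme, so $\lambda=\mu_z$. If $u_d$ were not ergodic, the flow would have an eigenfunction of frequency $j/d\ne0$. Its $d$th power would be a nonconstant $u_1$-invariant function. So $u_1$ is totally ergodic.

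Let $f$ be smooth, with values in $[-1,1]$, and constant outside a compact set. Two points of that set at distance $\eta$ stay within $O(k^C\eta)$ for $|t|\le k$, because $\mathrm{Ad}(u_t)$ is polynomial in $t$. A smooth time change only increases $C$. A word of $f(u_nz)$ is constant unless the orbit visits the compact set at one of its $k$ positions. So this sequence has polynomial word growth, with an exponent independent of $f$. Now apply Theorems \ref{main} and \ref{primes} to a countable dense family of such $f$.
\end{proof}

We now describe the proof for $\kappa=2$ and $\bar b=0$, ignoring the sieve weights. A typical element of $\cP_2$ is $qp$ with $q=N^{o(1)}$. By Cauchy--Schwarz it is enough to bound
\[
S=\E_{q,r}\,\E_m\,b(qm)b(rm)=\E_q\,\E_t\,b(t)G(qt),\qquad G(n)=\E_r\,r\ch_{r\mid n}\,b(n/r),
\]
where $q,r$ are random primes. The second expression has the form met by McNamara \cite{McN} in his work on Sarnak's conjecture, with $G$ in place of the Liouville function. We follow his idea. We average over translates and replace $b$ by its worst word $u$, which gives
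\[
|S|\le\E_q\,\E_t\max_u\big|\E_{h\le K}\,u(h)G(qt+qh)\big|+o(1).
\]
Then we replace $qt$ by a generic integer, and pay for the maximum over words with a high moment. In \cite{McN} the replacement is made by Tao's entropy decrement argument \cite{Tao}. Our primes are far too large for that, so we make the replacement by a moment bound as well. The observation that few words allow one to discard divisibility by large primes is due to Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler \cite{MRTTZ}, who used it to count sign patterns.

The function $G$ is unbounded and has sparse support. However, the winning words can be assembled into a bounded function $g$ such that $b(t)$ still correlates with $g(qt)$. This resembles the use of dual functions in \cite{GT08}. To keep the choice of word stable we use exponential weights, as in \cite{MT}. In the limit we get a joining of $\mu$ with the distribution of $g$ along random progressions. A theorem of Frantzikinakis and Host \cite{FH} shows that this joining is trivial when $q$ ranges over many scales. For Theorem \ref{allN} only one scale is available, and we adapt an argument of Jenvey \cite{Jen} instead.

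Since all of this saves only a factor $o(1)$, we cannot afford to lose a logarithm when we drop the condition that $p$ is prime. So we also have to sieve, and the required level of distribution again comes from counting words.

\subsection{Background and notation}\label{notation}
\begin{itemize}
\item The letters $p,q,r,\ell$ denote primes, and $\mathrm e(\alpha)=e^{2\pi i\alpha}$. For real $X$ we put $\E_{n\le X}=X^{-1}\sum_{1\le n\le X}$. The symbol $\E^{\log}$ denotes an average with weights proportional to $1/n$.
\item We call $b$ \emph{discrete}, with exponent $A'\ge1$, if it has only $O(k^{A'})$ distinct words of length $k$. This remains true after extension by zero. We then let $\cW_k$ consist of the words of length $k$ and their negatives. By Lemma \ref{rounding}, a sequence of polynomial word growth is a uniform limit of discrete sequences with $A'=2A+1$.
\item We fix $0<\delta<1/4$ and set
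\begin{gather*}
V=\log\log N,\qquad w=(\log N)^{1-\delta/2},\qquad w_1=\exp(V^2),\\
Q_0=\exp((\log N)^\delta),\qquad Q_1=\exp((\log N)^{1-\delta}).
\end{gather*}
\item We let $\nu_z$ be the indicator of the integers with no prime factor $\le z$, multiplied by $\prod_{\ell\le z}(1-1/\ell)^{-1}$. It has mean one and size $O(\log z)$. The function $\nu_w$ has period $W=\prod_{\ell\le w}\ell=\exp(O(w))$.
\item A \emph{block} $\cQ$ is the set of primes in an interval $(Q,\rho Q]\subset(Q_0,Q_1]$. Here $\rho_0\le\rho\le\log N$ for a fixed $\rho_0>1$. We write $\E_q=\E^{\log}_{q\in\cQ}$ and $L=\sum_{q\in\cQ}1/q$. Thus $1/\log N\le L=o(1)$.
\item We take $N$ large. Error terms may depend on $b,\delta,\kappa,\rho_0$ and on anything declared fixed. They are uniform in all other choices.
\end{itemize}

\section{Main Argument}\label{mainsec}

In this section we prove Theorems \ref{main} and \ref{primes}, and we prepare for Theorem \ref{allN}, which is completed in Section \ref{sec3}. We take $\cN=\cP_\kappa$. Sums of two squares are treated in Appendix \ref{squares}.

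Our first lemma says that functions with few words cannot detect divisibility by most primes.

\begin{lem}\label{removal}
Let $s,d\in\N$ and $P\ge1$ satisfy $(2P)^{4s}\le Y/d$. Let $p$ range over a set of primes in $(P,2P]$ not dividing $d$. For each $p$, let $a_p\colon\Z\to[-1,1]$ be supported on one residue class modulo $d$. Suppose that the array $(a_p(n+j))_{p,\,1\le j\le2Pd}$ takes at most $M$ values as $n$ ranges over the nonnegative multiples of $d$. Then
\[
\sum_p\big|\E_{n\le Y}(p\ch_{p\mid n}-1)a_p(n)\big|\ll M^{1/2s}(sP)^{1/2}/d .
\]
If $d\le Y^{1/2}$, $2P\le Y^{1/8}$ and $M\le Y^{1/48}$, the sum is $\ll P^{2/3}(\log Y)^{1/2}/d$.
\end{lem}
\begin{proof}
Changing the signs of the $a_p$, we may drop the absolute values. Let $c_p\in[1,d]$ represent the class supporting $a_p$. For each possible array $\alpha$ put
\[
\xi_p(\alpha,t)=\frac1p\sum_{0\le j<p}\big(p\ch_{p\mid c_p+d(t+j)}-1\big)\,\alpha(p,c_p+dj).
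\]
As a function of $t$, this has period $p$ and mean zero, and is bounded by $2$. Write $n=c_p+dt$, and average the $p$th term over the shifts $t\mapsto t+j$ with $0\le j<p$. Our sum is then at most
\[
\frac1Y\sum_{0\le t<Y/d}\max_\alpha\Big|\sum_p\xi_p(\alpha,t)\Big|+O(P^3/Y),
\]
and the error is $O(1/d)$.

Fix $\alpha$ and expand the $2s$th power of the sum over $p$. There are at most $(2P)^{2s}$ terms, each bounded by $4^s$ and of period at most $(2P)^{2s}$. So, up to an error $O(4^s)$, its average over $t<Y/d$ is what it would be if the residues $t\bmod p$ were independent. By Hoeffding's inequality, this average is at most $(CsP)^s$. Summing over $\alpha$ and using H\"older's inequality gives the first claim.

For the second, take $s$ maximal with $(2P)^{4s}\le Y^{1/2}$. Then $1\le s\ll\log Y$ and $Y^{1/2}\le(2P)^{8s}$, so $M^{1/2s}\le(2P)^{1/6}$.
\end{proof}

We also need a form of Brun's truncated inclusion--exclusion.

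\begin{lem}\label{trunc}
Let $\Phi$ be a function on the subsets of a finite set $I$, with $|\Phi|\le1$. Put $\tilde\Phi(R)=\sum_{R'\subset R}(-1)^{|R\setminus R'|}\Phi(R')$. Then $|\tilde\Phi(R)|\le2^{|R|}$, and for $D\in\N$
\[
\Big|\Phi(I)-\sum_{R\subset I,\ |R|<D}\tilde\Phi(R)\Big|\le3^D\binom{|I|}D .
\]
\end{lem}
\begin{proof}
If $|I|<D$, the left side vanishes by M\"obius inversion. Otherwise it is at most $1+\sum_{j<D}2^j\binom{|I|}j$, and $\binom{|I|}j\le\binom{|I|}D\binom Dj$.
\end{proof}

Define an average $\E^*_{m\le Y}$ as follows. Choose $\kappa-2$ independent primes in $(Q_0,Q_1]$ with logarithmic weights, and let $d$ be their product. Choose a prime $p\le Y/d$ uniformly, and put $m=dp$.

\begin{prop}\label{sieve}
Let $b$ have polynomial word growth with exponent $A$. Let $N^{1/2}\le Y\le N^2$, and let $F(m)=\sum_{i\le Q_1}c_ib(im)$ with real $c_i$ and $\sum|c_i|\le1$. Then
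\[
\E^*_{m\le Y}F(m)^2\le C_A\,\E_{m\le Y}\nu_w(m)F(m)^2+o(1).
\]
\end{prop}
\begin{proof}
Changing $b$ uniformly by $\e$ changes both sides by $O_A(\e)$. So we may assume that $b$ is discrete with exponent $A'=2A+1$. Put $a=F^2$, $\theta=1/(100A')$, $D=\lceil V^2\rceil$ and
\[
\cR_y(e)=\E_{m\le Y}\big(\ch_{e\mid m}-1/e\big)\nu_y(m)a(m).
\]
We first show that
\begin{equation}\label{typeI}
\sum_e|\cR_{w_1}(e)|\ll w_1^{-1/4},\qquad\sum_e|\cR_w(e)|\ll(\log N)^{-\delta/5}.
\end{equation}
In the first sum, $e\le Y^\theta$ is squarefree with all prime factors above $w_1$. In the second, $e$ is a product of fewer than $D$ distinct primes in $(w,w_1]$. We treat them together, with $(y,z)=(w_1,Y)$ and $(y,z)=(w,w_1)$ respectively. By the triangle inequality we may replace $a$ by $a_0(m)=b(im)b(i'm)$.

Apply Lemma \ref{trunc} with $\Phi$ the indicator of the empty set. It writes the condition that $m$ has no prime factor $\le y$ as $\sum_c\pm\ch_{c\mid m}$ plus an error, where $c$ runs over products of fewer than $D$ distinct primes $\le y$. Since
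\begin{equation}\label{tail}
\frac1{D!}\Big(3\sum_{\ell\le w_1}\frac1\ell\Big)^D\ll\frac1{w_1},
\end{equation}
the error contributes $O(\log y/(ew_1))$ to $\cR_y(e)$, which is acceptable. If $e=p_1\cdots p_k$ with $p_1<\dots<p_k$, and $e_j=p_1\cdots p_j$, then
\[
\ch_{e\mid m}-\frac1e=\sum_{j\le k}\frac{e_j}e\cdot\frac1{p_j}\,\ch_{e_{j-1}\mid m}\,(p_j\ch_{p_j\mid m}-1).
\]
The sum over the cofactor $e/e_j$ costs $O(\log z)$. It remains to bound
\begin{equation}\label{telescoped}
\log y\,\log z\sum_c\sum_{e'}\sum_p\frac1p\big|\E_{m\le Y}(p\ch_{p\mid m}-1)\ch_{ce'\mid m}\,a_0(m)\big|,
\end{equation}
where $e'p$ lies in the range allowed for $e$. Split $p$ into ranges $(P,2P]$ with $P\ge y$, and use Lemma \ref{removal} with modulus $d=ce'$. The array is determined by two words of $b$, so $M\ll(PdQ_1)^{2A'}$. Also $c\le w_1^D=Q_1^{o(1)}$.

In the first case $Pd\le Y^{\theta+o(1)}$, so $M\le Y^{1/48}$. Then \eqref{telescoped} is $\ll(\log N)^5w_1^{-1/3}$. In the second case $M\le Q_1^{O(1)}$, and we may take $s=\lceil\log Q_1\rceil$. Then \eqref{telescoped} is $\ll V^8(s/w)^{1/2}\ll V^8(\log N)^{-\delta/4}$. This proves \eqref{typeI}.

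Now expand in the same way the condition that $m$ has no prime factor in $(w,w_1]$. By \eqref{tail} and the second bound in \eqref{typeI},
\begin{equation}\label{w1w}
\E_{m\le Y}\nu_{w_1}a=\E_{m\le Y}\nu_wa+o(1).
\end{equation}

Finally let $d$ be as in the definition of $\E^*$. It is squarefree with probability $1-o(1)$, and we assume that it is. Consider the primes $\ell\in(w_1,Y^{\theta/4}]$ not dividing $d$. The linear upper bound sieve \cite{FI} gives weights $|\lambda_e|\le1$, supported on squarefree products $e\le Y^{\theta/2}$ of these primes, with
\[
\lambda_1=1,\qquad\sum_{e\mid m}\lambda_e\ge0,\qquad\sum_e\frac{\lambda_e}e\ll\prod_\ell\Big(1-\frac1\ell\Big)\ll\frac{\log w_1}{\theta\log Y}.
\]
Apply them to the nonnegative sequence $\ch_{d\mid m}\nu_{w_1}(m)a(m)$. This gives
\[
\frac1Y\sum_{Y^{\theta/4}<p\le Y/d}a(dp)\ll\frac{\E_{m\le Y}\nu_{w_1}a}{\theta d\log Y}+\sum_e|\cR_{w_1}(de)|,
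\]
with an absolute constant. Multiply by $Y/\pi(Y/d)\ll d\log Y$ and average over $d$. Each $d$ has probability $O(1/d)$, and each integer has $O((\log N)^\kappa)$ representations as $de$. So the remainders contribute $o(1)$ by \eqref{typeI}. The proposition follows from \eqref{w1w}.
\end{proof}

The main work is in the following bilinear estimate. For a block $\cQ$, a number $Z\in[N,N^2]$ and coefficients $\beta_q\in[-1,1]$, put
\begin{equation}\label{defS}
S=\E_q\E_r\,\beta_q\beta_r\,\E_{m\le Z/(qr)}\nu_w(m)b(qm)b(rm).
\end{equation}

\begin{thm}\label{bilinear}
Let $b$ be totally ergodic with polynomial word growth and $\bar b=0$. Choose $\cQ$, $Z$ and $\beta$ arbitrarily for each $N$. Then $S=o(1)$ in each of these cases:
\begin{enumerate}
\item[(i)] $\rho\to\infty$;
\item[(ii)] $\rho$ is fixed, and $b$ satisfies the hypotheses of Theorem \ref{allN}.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{allN}, assuming Theorem \ref{bilinear}]
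Replacing $b$ by $(b-\bar b)/2$, we may assume $\bar b=0$. For Theorem \ref{main} we may assume $\omega\le\log N$, since a longer range can be cut into such pieces. For Theorem \ref{allN} we let $\omega>1$ be fixed. Let $X\in[N,\omega N]$ be random, with $\log X$ uniform.

By a theorem of Landau, $|\cP_\kappa\cap[1,X]|\sim XV^{\kappa-1}/((\kappa-1)!\log N)$. The reciprocals of the primes in $(Q_0,Q_1]$ sum to $(1-2\delta)V+o(1)$. If $d$ is a product of $\kappa-1$ of them, then $\pi(X/d)\sim X/(d\log N)$. Tuples with a repeated prime, or with last prime at most $Q_1$, are negligible. Hence
\begin{equation}\label{factor}
b_\cN(X)=\E^{\log}_{Q_0<q\le Q_1}\E^*_{m\le X/q}b(qm)+O_\kappa(\delta)+o(1).
\end{equation}
Fix a small $\eta>0$ and put $\rho=\omega^\eta$. Split the primes in $(Q_0,Q_1]$ into blocks, leaving a remainder of weight $o(1)$. Let $\phi(X)$ be the sign of $b_\cN(X)$.

Fix a block. Let $Y\in[N/Q,\omega N/Q]$ and $Z\in[NQ,\omega NQ]$ have uniform logarithms. For $q,r\in\cQ$, the laws of $qY$ and $X$ differ by $O(\eta)$ in total variation, and so do those of $qrY$ and $Z$. With $F_Y(m)=\E_q\phi(qY)b(qm)$ we get
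\[
\E_X\,\phi(X)\,\E_q\E^*_{m\le X/q}b(qm)=\E_Y\E^*_{m\le Y}F_Y(m)+O(\eta).
\]
By Cauchy--Schwarz and Proposition \ref{sieve}, the square of the main term is at most
\[
C_A\,\E_Y\E_{m\le Y}\nu_wF_Y^2+o(1)=C_A\,\E_ZS+O_A(\eta)+o(1).
\]
Here $S$ is formed with $\beta_q=\phi(Z/q)$, since $\phi(qY)\phi(rY)=\phi(Z/r)\phi(Z/q)$ when $Z=qrY$. The choices in Theorem \ref{bilinear} are arbitrary, so $S=o(1)$ uniformly. Averaging over blocks gives $\E_X|b_\cN(X)|\ll_{A,\kappa}\delta+\eta^{1/2}+o(1)$. Thus $\E_X|b_\cN(X)|\to0$, which is Theorem \ref{main}.

For fixed $\omega$, Landau's formula gives $b_\cN(X)=b_\cN(N)+O(\omega-1)+o(1)$. Letting $\omega\to1$ proves Theorem \ref{allN}.
\end{proof}

\subsection{Removing the Small Primes}
The weight $\nu_w$ is still unbounded. We will replace it by $\nu_{w_0}$, with $w_0$ fixed, by counting words at many different lengths.

\begin{lem}\label{thin}
Let $2\le y<z$, let $h_1,\dots,h_k\in\Z$, and let $\cA\subset[-1,1]^k$ be finite. Call a prime $\ell\in(y,z]$ \emph{bad} if the $h_i$ are not distinct modulo $\ell$. If $n$ is uniform modulo $\prod_{\ell\le z}\ell$, then
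\[
\E_n\max_{a\in\cA}\big|\E_{i\le k}\,a_i\,(\nu_z-\nu_y)(n+h_i)\big|\ll\log z\,\Big(\sqrt{\frac{\log2|\cA|}k}+\frac{k^2}y+\sum_{\ell\text{ bad}}\frac k\ell\Big).
\]
\end{lem}
\begin{proof}
For $\ell\in(y,z]$ let $I_\ell=\{i:\ell\mid n+h_i\}$. These sets are independent of each other and of the residues of $n$ modulo the primes $\le y$. Compare $I_\ell$ with a set containing each $i$ independently with probability $1/\ell$. The total variation distance is always $O(k/\ell)$. If $\ell$ is not bad, then $I_\ell$ equals each singleton with probability $1/\ell$ and is otherwise empty, so the distance is $O(k^2/\ell^2)$.

The maximum is $O(\log z)$, so replacing every $I_\ell$ in this way costs the last two terms. Afterwards, condition on the primes $\le y$. The $k$ values of $\nu_z-\nu_y$ are now independent, with mean zero and size $O(\log z)$. Hoeffding's inequality and a union bound give the first term.
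\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
By Proposition \ref{sieve} with $\kappa=2$ and $F=b$, it suffices to show that $\E_{n\le N}\nu_wb^2\to\int x(0)^2d\mu$. Let $b'$ be discrete and within $\e$ of $b$, and fix a large $w_0$. For $y=w_0,w_0^2,w_0^4,\dots$ below $w$, put
\begin{equation}\label{steps}
z=\min(y^2,w),\qquad k=\lceil(\log y)^5\rceil .
\end{equation}
Average $\E_{n\le N}(\nu_z-\nu_y)b'^2$ over the shifts $h_i=i$, and apply Lemma \ref{thin} to the words of $b'^2$. No prime is bad, and we get the bound $O_{b'}(1/\log y)$. Summing over $y$,
\[
\E_{n\le N}\nu_wb^2=\E_{n\le N}\nu_{w_0}b^2+O(\e)+O_{b'}(1/\log w_0)+o(1).
\]
Any limiting distribution of $T^nb$ along a residue class modulo $d$ is $T^d$-invariant and at most $d\mu$. By total ergodicity it equals $\mu$. So the main term tends to $\int x(0)^2d\mu$. Let $w_0\to\infty$ and then $\e\to0$.
\end{proof}

For the bilinear estimate we need a two-dimensional version. Let $b$ be discrete. We say that $B\colon\Z\to[-1,1]$ \emph{follows $b$ along $q$} if, for all $n$ and all $k\le V^6$, the vector $(B(n+qi))_{i\le k}$ is within $O(V^{-4})$ of the convex hull of $\cW_k$ in the supremum norm. Our examples have the form
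\begin{equation}\label{follow}
B(n)=\E_{h\le K}\,v_{n-qh}(h),
\end{equation}
where $K\ge V^{10}$ is an integer and each $v_n$ lies in the convex hull of $\cW_K$. These follow $b$ along $q$, because for $i\le k$ we have
\[
B(n+qi)=\frac1{K-k+1}\sum_{0\le h\le K-k}v_{n-qh}(h+i)+O(k/K).
\]

\begin{cor}\label{thin2}
Let $b$ be discrete and let $w_0$ be large and fixed. For each $q,r\in\cQ$, let $B_{q,r}$ follow $b$ along $q$, and let $B'_{q,r}$ follow $b$ along $r$. Then
\[
\E_q\E_r\big|\E_{n\le Z}(\nu_w-\nu_{w_0})(n)B_{q,r}(n)B'_{q,r}(n)\big|\le\frac{C_b}{\log w_0}+o(1).
\]
\end{cor}
\begin{proof}
Take $y,z,k$ as in \eqref{steps}, and consider the part $\nu_z-\nu_y$ of the weight. Average over the $k^2$ shifts $qi+rj$ with $i,j\le k$. On this grid the rows of $B_{q,r}$ and the columns of $B'_{q,r}$ are convex combinations of elements of $\cW_k$, up to $O(V^{-4})$. So the average over $n$ is at most
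\[
\E_n\max_{a\in\cA}\big|\E_{i,j\le k}\,a_{ij}\,(\nu_z-\nu_y)(n+qi+rj)\big|+O(V^{-4}),
\]
where $n$ is uniform modulo $W$, and $\cA$ consists of the arrays $a_{ij}=u_j(i)u'_i(j)$ with $u_j,u_i'\in\cW_k$. The point is that $\log|\cA|\ll k\log k$, while the grid has $k^2$ points.

If $\ell$ is bad, then $r\equiv qi/j\pmod\ell$ for some $0<|i|,|j|<k$. By the Brun--Titchmarsh inequality this has probability $O(k^2/\ell)$. After averaging over $q,r$, Lemma \ref{thin} therefore gives the bound
\[
\ll\log y\,\Big(\sqrt{\frac{\log k}k}+\frac{k^4}y\Big)+V^{-4}\ll\frac1{\log y}+V^{-4}.
\]
Now sum over the $O(\log V)$ values of $y$.
\end{proof}

\subsection{The Dilation Argument}
Fix $\cQ$, $Z$ and $\beta$. For $R\subset\cQ$ define
\[
G_R(n)=\begin{cases}L^{-1}\beta_r\,\nu_w(n)\,b(n/r)&\text{if exactly one }r\in R\text{ divides }n,\\0&\text{otherwise.}\end{cases}
\]
Put $G=G_\cQ$ and $G^{(p)}=G_{\cQ\setminus\{p\}}$. These functions are $O(V/L)$, and $G$ differs from $G^{(p)}$ only at multiples of $p$. We have no useful bound for the number of words of $G$. But a short pattern in $G$ typically involves few primes $r$, and this lets us use Lemma \ref{removal}.

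\begin{prop}\label{drop}
Let $b$ be discrete. For each $p\in\cQ$, let $H_p$ be a set of at most $J=V^{30}/L$ integers in $[-Q_1^2,Q_1^2]$. Let $a_p(n)\in[-1,1]$ be a function of $n\bmod W$ and of the values $G^{(p)}(n+h)$, $h\in H_p$. Then
\[
\E_p\big|\E_{n\le Z}(p\ch_{p\mid n}-1)a_p(n)\big|\ll(\log N)^{-10}.
\]
\end{prop}
\begin{proof}
Extend the rule defining $a_p$ to arbitrary inputs, keeping its values in $[-1,1]$. For $R\subset\cQ\setminus\{p\}$, let $a_{p,R}(n)$ be the value obtained by using $G_R$ in place of $G^{(p)}$. Let $I_p(n)$ be the set of $r\in\cQ\setminus\{p\}$ which divide $n+h$ for some $h\in H_p$. Then $a_p(n)=a_{p,I_p(n)}(n)$. Lemma \ref{trunc} with $D=\lceil V^{31}\rceil$ gives
\[
a_p(n)=\sum_{|R|<D}\ch_{R\subset I_p(n)}\,\tilde a_{p,R}(n)+O\Big(3^D\sum_{|R|=D}\ch_{R\subset I_p(n)}\Big).
\]
Let $\Pi_R$ be the product of the primes in $R$. For $|R|\le D$ we have $\Pi_R\le Q_1^D\le e^w$. The condition $R\subset I_p(n)$ is a union of at most $J^{|R|}$ classes modulo $\Pi_R$, which is coprime to $p$. So the error term contributes $O((3JL)^D/D!)=O(e^{-D})$.

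For the main terms, fix $R$ and put $d=W\Pi_R$. For each $p\notin R$, split the set where $R\subset I_p(n)$ into at most $WJ^{|R|}$ classes modulo $d$, and number these classes. For each number, and each range $(P,2P]$ of $p$, apply Lemma \ref{removal} to the restrictions of $2^{-|R|}\tilde a_{p,R}$ to the corresponding classes. If $d\mid n$, the array at $n$ is determined by the values
\[
b(n/r+i),\qquad r\in R,\quad|i|\le2Pd+Q_1^2 .
\]
So $M\le\exp(O(Dw))=N^{o(1)}$, and the second bound of the lemma applies. Each $p$ has weight $1/(pL)$. The main terms therefore contribute
\[
\ll\frac{(\log N)^{1/2}}{LQ^{1/3}}\sum_R\frac{(2J)^{|R|}}{\Pi_R}\ll(\log N)^2\,Q^{-1/3}\exp(2V^{30}).
\]
This is acceptable because $Q\ge Q_0$.
\end{proof}

We can now pass from $S$ to a correlation with a bounded function.

\begin{prop}\label{model}
Let $b$ have polynomial word growth and let $\e>0$. There is a constant $C$, and for each choice of $N,\cQ,Z,\beta$ a function $g\colon\Z\to[-C,C]$, such that
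\begin{equation}\label{modela}
|S|\le\E_q\,\beta_q\,\E_{t\le Z/q}b(t)g(qt)+\e+o(1).
\end{equation}
Moreover, for every fixed $J$ and every fixed continuous function $\Phi$,
\begin{equation}\label{modelb}
\E_q\E_{t\le Z/q}\Phi\big((g(qt+qj))_{|j|\le J}\big)=\E_q\E_{n\le Z}\Phi\big((g(n+qj))_{|j|\le J}\big)+o(1).
\end{equation}
\end{prop}
\begin{proof}
Our function will satisfy $|g|\le\nu_{w_0}$ for some fixed $w_0$. Thus a uniform change of $b$ by $\e/10$ changes each side of \eqref{modela} by at most $\e/5+o(1)$, and we may assume that $b$ is discrete.

\emph{Step 1: the worst word.} Integers with two prime factors in $\cQ$ are negligible, in the sense that
\begin{equation}\label{two}
L^{-1}\,\E_{n\le Y}\,\nu_w(n)\sum_{r\ne r'\in\cQ}\ch_{rr'\mid n}\ll L=o(1)\qquad(Y\ge N^{1/2}).
\end{equation}
The terms $q=r$ in \eqref{defS} are also negligible. Writing $t=rm$, we find
\[
S=\E_q\,\beta_q\,\E_{t\le Z/q}b(t)G^{(q)}(qt)+o(1).
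\]
Let $K=\lceil V^{10}/L\rceil$, so that $K\le(\log N)^2$. Averaging over the shifts $t\mapsto t+h$ gives
\[
|S|\le\E_q\E_{n\le Z}\,q\ch_{q\mid n}\max_{u\in\cW_K}\E_{h\le K}\,u(h)G^{(q)}(n+qh)+o(1).
\]
By Proposition \ref{drop} we may delete the factor $q\ch_{q\mid n}$. After that we may replace $G^{(q)}$ by $G$, since this only affects the multiples $n$ of $q$. Hence
\begin{equation}\label{worst}
|S|\le\E_q\E_{n\le Z}\max_{u\in\cW_K}\E_{h\le K}\,u(h)G(n+qh)+o(1).
\end{equation}

\emph{Step 2: a stable choice of word.} Given $n$ and $q$, let $s_u=\E_{h\le K}u(h)G(n+qh)$. Give $u\in\cW_K$ a probability $\pi_u$ proportional to $\exp(V^2s_u)$, and put $v_{n,q}=\sum_u\pi_uu$. We have
\[
V^2\sum_u\pi_us_u+\sum_u\pi_u\log\frac1{\pi_u}=\log\sum_u\exp(V^2s_u)\ge V^2\max_us_u .
\]
The entropy term is at most $\log|\cW_K|\ll V$. So using $v_{n,q}$ in place of the best word in \eqref{worst} costs $O(1/V)$. Define
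\[
B_q(n)=\E_{h\le K}\,v_{n-qh,q}(h),\qquad B=\E_qB_q .
\]
Shifting $n$ in \eqref{worst}, and then using \eqref{two} again, we get
\begin{equation}\label{dual}
|S|\le\E_{n\le Z}G(n)B(n)+o(1)=\E_r\,\beta_r\,\E_{t\le Z/r}\,b(t)\,(\nu_wB)(rt)+o(1).
\end{equation}

For $p\ne q$, define $B_q^{(p)}$ in the same way as $B_q$, but from $G^{(p)}$. At most one of the numbers $n+qh$, $h\le K$, is divisible by $p$. So each exponent $V^2s_u$ changes by $O(V^3/(KL))=O(V^{-7})$. It follows that
\begin{equation}\label{stable}
\sup_n\big|B_q(n)-B_q^{(p)}(n)\big|\ll V^{-7}.
\end{equation}
Note that $B_q^{(p)}(n)$ is a function of the values $G^{(p)}(n+qh)$ with $|h|<K$.

\emph{Step 3: the small primes.} Let $\Delta=\nu_w-\nu_{w_0}$, which is $O(V)$, and let $K'=\lceil V^{10}\rceil$. As in Step 1,
\begin{multline*}
\big|\E_r\,\beta_r\,\E_{t\le Z/r}\,b(t)\,(\Delta B)(rt)\big|\\
\le\E_q\E_r\E_{n\le Z}\,r\ch_{r\mid n}\max_{u\in\cW_{K'}}\E_{h\le K'}\,u(h)\,(\Delta B_q)(n+rh)+o(1).
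\end{multline*}
Fix $q$ and discard the term $r=q$. By \eqref{stable} we may replace $B_q$ by $B_q^{(r)}$. The maximum then depends on $n\bmod W$ and on at most $2KK'$ values of $G^{(r)}$. So Proposition \ref{drop} lets us delete the factor $r\ch_{r\mid n}$, after which we return to $B_q$.

Let $u_n$ attain the maximum, and put $B'_{q,r}(n)=\E_{h\le K'}u_{n-rh}(h)$. The right side becomes
\[
\E_q\E_r\E_{n\le Z}\,\Delta(n)B_q(n)B'_{q,r}(n)+o(1).
\]
Both $B_q$ and $B'_{q,r}$ have the form \eqref{follow}, along $q$ and $r$ respectively. By Corollary \ref{thin2} this is at most $\e+o(1)$ once $w_0$ is large. Together with \eqref{dual}, this proves \eqref{modela} for $g=\nu_{w_0}B$.

\emph{Step 4: proof of \eqref{modelb}.} By the Weierstrass theorem we may take $\Phi$ to be a monomial. Expand each factor $B$ as an average. It suffices to show that
\[
\E_p\E_{n\le Z}(p\ch_{p\mid n}-1)\prod_i(\nu_{w_0}B_{q_i})(n+pj_i)=o(1)
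\]
for a fixed finite list of integers $j_i$, uniformly in the primes $q_i\in\cQ$. Discard the terms $p=q_i$, replace each $B_{q_i}$ by $B_{q_i}^{(p)}$ using \eqref{stable}, and apply Proposition \ref{drop}.
\end{proof}

\subsection{Joinings and Progressions with Prime Steps}\label{joinings}
Let $b$ be as in Theorem \ref{bilinear}. Fix $\e>0$ and take $g$ from Proposition \ref{model}. Choose $q\in\cQ$ and $t\le Z/q$ at random, and consider
\[
(x,\beta,x')=\big(T^tb,\ \beta_q,\ (g(qt+qj))_{j\in\Z}\big)\in\Omega\times[-1,1]\times[-C,C]^\Z .
\]
Let $\sigma$ be a limit of the laws of this triple along a subsequence of $N$. It is invariant under $T\times\mathrm{id}\times T$, and the law of $x$ is $\mu$. Let $\mu'$ be the law of $x'$. By \eqref{modelb}, $\mu'$ is also the limiting law of $(g(n+qj))_j$ with $n\le Z$ uniform. By \eqref{modela}, Theorem \ref{bilinear} will follow if every such limit satisfies
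\begin{equation}\label{goal}
\int\beta\,x(0)\,x'(0)\,d\sigma=0 .
\end{equation}

\begin{lem}\label{disj}
If $\mu$ and $\mu'$ are disjoint, then \eqref{goal} holds.
\end{lem}
\begin{proof}
Let $\sigma_\beta$ be the projection of the signed measure $\beta\sigma$ to the pair $(x,x')$. It is invariant, and $|\sigma_\beta|\le\mu\times\mu'$ by disjointness. Its first marginal is a multiple of $\mu$, by ergodicity. Call its second marginal $\mu'_\beta$. Then $\mu\times\mu'+\frac12(\sigma_\beta-\mu\times\mu'_\beta)$ is a joining of $\mu$ and $\mu'$. Hence $\sigma_\beta=\mu\times\mu'_\beta$, and \eqref{goal} follows from $\bar b=0$.
\end{proof}

A \emph{$J$-fold correlation} is a sequence $\Psi(s)=\int\prod_{i\le J}f_i\circ T^{a_is}$, where $T$ is an invertible transformation preserving a probability measure, $|f_i|\le1$ and $a_i\in\Z$. For fixed $a_i$, functions $|\phi_i|\le1$ and $s=O(Q_1)$, the average $\E_{n\le Z}\prod_i\phi_i(g(n+a_is))$ is uniformly within $o(1)$ of such a sequence: work in the cyclic group of order $\lfloor Z\rfloor$.

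We use two known results. The first is the Gowers uniformity of the $W$-tricked primes \cite{GT10,GT12,GTZ}, combined with the generalized von Neumann inequality for commuting transformations \cite[Lemma 3.5]{FHK}.

\begin{thm}\label{gtz}
Given $J$ and $\e>0$, there is $z$ such that, for all large $P$ and all $J$-fold correlations $\Psi$,
\[
\Big|\sum_{p\le P}\Psi(p)\log p-\sum_{s\le P}\nu_z(s)\Psi(s)\Big|\le\e P .
\]
\end{thm}

\begin{thm}[{\cite[Section 3]{FH}}]\label{fh}
Let $(X,\lambda,T)$ be an invertible measure preserving system. The limits
\[
\int\prod_{|j|\le J}f_j(x_j)\,d\tilde\lambda=\lim_{P\to\infty}\frac1{\pi(P)}\sum_{\ell\le P}\int\prod_{|j|\le J}f_j\circ T^{\ell j}\,d\lambda\qquad(f_j\in L^\infty(\lambda))
\]
exist and define a shift invariant measure $\tilde\lambda$ on $X^\Z$. This system is disjoint from every totally ergodic system of zero entropy.
\end{thm}

The first theorem shows that a correlation cannot distinguish a random prime from a random product of a small prime and a large one.

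\begin{lem}\label{dilate}
Given $J$ and $\e>0$, there is $H$ with the following property. If $\cL$ is a fixed finite set of primes with $\sum_{\ell\in\cL}1/\ell\ge H$, then for large $N$ and all $J$-fold correlations $\Psi$,
\[
\Big|\E_q\Psi(q)-\E^{\log}_{\ell\in\cL}\,\E^{\log}_{Q/\ell<q\le\rho Q/\ell}\Psi(\ell q)\Big|\le\e .
\]
\end{lem}
\begin{proof}
We have $\log q\sim\log Q$ in all these ranges. Apply Theorem \ref{gtz}, with a smaller $\e$, to $\Psi(s)$ and to $\Psi(\ell s)$, and sum by parts. For a suitable $z$, and for $\ell>z$, the averages of $\Psi(q)$ and $\Psi(\ell q)$ are within $\e/4$ of
\[
\frac1{\log\rho}\sum_{Q<s\le\rho Q}\frac{\nu_z(s)\Psi(s)}s\qquad\text{and}\qquad\frac1{\log\rho}\sum_{Q<s\le\rho Q}\ell\ch_{\ell\mid s}\frac{\nu_z(s)\Psi(s)}s
\]
respectively. The primes $\ell\le z$ have total weight $O_z(1/H)$. The periodic function $\E^{\log}_{\ell\in\cL}\ell\ch_{\ell\mid s}$ has mean one and variance at most $1/H$. By Cauchy--Schwarz, the remaining error is $O_z(H^{-1/2})+o(1)$.
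\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}(i)]
Let $\phi_j$ be continuous functions with $|\phi_j|\le1$, and put
\[
I(a)=\int\prod_{|j|\le J}\phi_j(x'(aj))\,d\mu'.
\]
Since $\rho\to\infty$, for fixed $\ell$ we may replace the range $(Q/\ell,\rho Q/\ell]$ in Lemma \ref{dilate} by $(Q,\rho Q]$, at a cost of $o(1)$. Letting $N\to\infty$, we obtain
\[
I(1)=\lim_{P\to\infty}\E^{\log}_{\ell\le P}I(\ell).
\]
This agrees with the unweighted limit in Theorem \ref{fh}, because that limit exists. So $\mu'$ is the image of $\tilde\mu'$ under the factor map $(x'_j)_j\mapsto(x_j'(0))_j$. Polynomial word growth implies that $\mu$ has zero entropy. Hence $\mu$ and $\mu'$ are disjoint, and Lemma \ref{disj} applies.
\end{proof}

\section{Proof of Theorem \ref{allN}}\label{sec3}

It remains to prove \eqref{goal} when $\rho$ is fixed. We keep the notation of Subsection \ref{joinings}. We can no longer rescale the range of $q$, so Theorem \ref{fh} is not available. We prove two spectral properties of $\mu'$ instead.

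\begin{prop}\label{ac}
The spectral measure $\vartheta$ of $x'(0)$ gives no mass to any Lebesgue null set of irrational points.
\end{prop}
\begin{proof}
It suffices to treat a compact null set $E$ of irrational points. Let $\lambda_{N,\alpha}$ be the law of $q\alpha\bmod1$ for $q\in\cQ$. Comparing Fourier coefficients shows that
\[
\vartheta=\lim_N\int_\T\lambda_{N,\alpha}\,\frac1Z\Big|\sum_{n\le Z}g(n)\mathrm e(n\alpha)\Big|^2d\alpha .
\]
The weight has total mass at most $C^2$. Suppose that $\vartheta(E)>0$. Taking shrinking neighbourhoods of $E$, we find $\alpha_N$ such that a subsequence of $\lambda_{N,\alpha_N}$ tends to a measure $\lambda$ with $\lambda(E)>0$.

Then $\hat\lambda(j)\ne0$ for some $j\ne0$. The sequence $\mathrm e(js\alpha_N)$ is a $2$-fold correlation. By Theorem \ref{gtz}, along a subsequence its logarithmic average over some fixed residue class in $(Q,\rho Q]$ stays away from zero. Summing a geometric series, and passing to a further subsequence, we get $\alpha_N=a/d+\xi_N/Q$ with $a/d$ fixed and $\xi_N\to\xi\in\R$. If $\xi=0$, then $\lambda$ is supported on rational points. If $\xi\ne0$, then $\lambda$ is absolutely continuous, because the limiting law of $q/Q$ is absolutely continuous by the prime number theorem. In both cases $\lambda(E)=0$, a contradiction.
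\end{proof}

The next lemma is a uniform version of the argument of Jenvey \cite{Jen}.

\begin{lem}\label{jenvey}
Let $\alpha$ be irrational, and let $T$ be invertible and preserve a probability measure. Let $f_i$ for $|i|\le J$, and $\psi_m$ for integers $M<m\le2M$, be functions bounded by $1$. Suppose that $\psi_m\circ T^m=\mathrm e(\alpha)\psi_m$. Then, with $k=2J+1$,
\[
\Big|\frac1M\sum_m\int\psi_m\prod_{|i|\le J}f_i\circ T^{im}\Big|^{2^k}\ll_J\frac1M .
\]
\end{lem}
\begin{proof}
Put $\psi_m=0$ outside $(M,2M]$. Fix $i$, compose the $m$th integrand with $T^{-im}$, and use Cauchy--Schwarz to remove $f_i$. The square of the modulus of the sum is at most
\[
\sum_{|s|\le M}\Big|\sum_m\int\big(\psi_m\cdot\overline{\psi_{m+s}}\circ T^{-is}\big)\prod_{j\ne i}\big(f_j\cdot\overline{f_j}\circ T^{(j-i)s}\big)\circ T^{jm}\Big| .
\]
The inner sums have the original form, with one function fewer. After $k$ such steps, the left side of the lemma is
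\[
\ll_JM^{-k-1}\sum_m\sum_{s\in\Z^k}\Big|\int\prod_{\epsilon\in\{0,1\}^k}\mathcal C^{|\epsilon|}\psi_{m+\epsilon\cdot s}\circ T^{-\sum_ii\epsilon_is_i}\Big|,
\]
where $\mathcal C$ is complex conjugation. Only terms with every $m+\epsilon\cdot s\in(M,2M]$ contribute. Let $\Pi$ be the product of these $2^k$ integers. Composing the integrand with $T^\Pi$ multiplies it by $\mathrm e(\alpha\Pi\Sigma)$, where
\[
\Sigma=\sum_\epsilon\frac{(-1)^{|\epsilon|}}{m+\epsilon\cdot s}=\int_0^\infty e^{-mt}\prod_i(1-e^{-s_it})\,dt .
\]
If no $s_i$ vanishes, the last integrand has constant sign. Then $\Pi\Sigma$ is a nonzero integer, and the term is zero. There are $O_J(M^k)$ other terms.
\end{proof}

\begin{prop}\label{noeig}
If $\alpha$ is irrational, then $\mathrm e(\alpha)$ is not an eigenvalue of $\mu'$.
\end{prop}
\begin{proof}
Let $F_a(x')=\prod_{|i|\le J}\phi_i(x'(ai))$, with $\phi_i$ real, continuous and bounded by $1$. The functions $F_1$ span a dense subspace of $L^2(\mu')$. So it suffices to show that the projection $\psi$ of $F_1$ to the $\mathrm e(\alpha)$-eigenspace vanishes.

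Fix $0<\e'<1$ and put $\eta=\e'\min(1,\log\rho)$. Take $H$ from Lemma \ref{dilate}, for $(4J+2)$-fold correlations and error $\e'$. Let $\cL$ be the set of primes in a union of consecutive intervals $(M,(1+\eta)M]$, starting at a large $M_0$, with $\sum_{\ell\in\cL}1/\ell\ge H$. For each of these finitely many $M$, choose $q\in(Q/M,\rho Q/M]$ with logarithmic weights. After passing to a subsequence, the law of $(g(n+qj))_j$ converges to a shift invariant measure $\mu'_M$.

For $\ell\in(M,(1+\eta)M]$, replacing $Q/\ell$ by $Q/M$ in Lemma \ref{dilate} costs $O(\e')$. Hence for every $h$,
\[
\int F_1\cdot F_1\circ T^h\,d\mu'=\E^{\log}_{\ell\in\cL}\int F_\ell\cdot F_\ell\circ T^{\ell h}\,d\mu'_M+O(\e'),
\]
with a constant independent of $h$. Multiply by $\mathrm e(-h\alpha)$ and average over $h$. The mean ergodic theorem gives
\[
\|\psi\|_2^2=\E^{\log}_{\ell\in\cL}\int F_\ell\,\psi_\ell\,d\mu'_M+O(\e'),
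\]
where $|\psi_\ell|\le1$ and $\psi_\ell\circ T^\ell=\mathrm e(\alpha)\psi_\ell$. On each interval apply Lemma \ref{jenvey} to the functions $(M/\ell)\psi_\ell$, taking zero at all other integers. The interval contains $\gg_\eta M/\log M$ primes, so the main term tends to zero as $M_0\to\infty$. Thus $\|\psi\|_2^2\ll\e'$ for every $\e'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}(ii)]
Suppose first that the spectral measure of $x(0)$ is singular. It has no rational atoms, because $\mu$ is totally ergodic and $\bar b=0$. By Proposition \ref{ac} it is singular to $\vartheta$. Since $\beta$ is invariant, the spectral measure of $\beta x'(0)$ is at most $\vartheta$. Functions with mutually singular spectral measures are orthogonal, so \eqref{goal} holds.

Suppose now that $\mu$ is measurably distal. We use the fact that two ergodic systems with no common eigenvalue other than $1$ are disjoint if one of them is measurably distal; see \cite{Berg,MRR}. The eigenvalues of $\mu$ other than $1$ form a countable set containing no root of unity. By Proposition \ref{noeig}, almost every ergodic component of $\mu'$ has none of them, and so is disjoint from $\mu$. Decomposing a joining into ergodic components, we see that $\mu$ and $\mu'$ are disjoint. Lemma \ref{disj} gives \eqref{goal}.
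\end{proof}

\appendix
\section{Sums of two squares}\label{squares}

Let $\cN_0$ be the set of integers all of whose prime factors are $1$ modulo $4$. By Landau's method, $|\cN_0\cap[1,X]|\sim cX/\sqrt{\log X}$ for some $c>0$. Every sum of two squares is uniquely $jn$, where $n\in\cN_0$ and $j$ is a square or twice a square with no prime factor $1$ modulo $4$. The values $j>J$ account for a proportion which tends to zero as $J\to\infty$.

For fixed $j$, the sequence $b(jn)$ has polynomial word growth. As in the proof of Theorem \ref{primes}, it is generic for a factor of $(\Omega,\mu,T^j)$, so it is totally ergodic with mean $\bar b$. Distality and singularity of the spectral measure are also inherited. So it suffices to prove Theorems \ref{main} and \ref{allN} for $\cN_0$. We make three changes in Section \ref{mainsec}.

First, everywhere except in Theorem \ref{gtz} and Lemma \ref{dilate}, we define $\nu_z$ using only the primes $\ell\not\equiv1\pmod4$, and we sieve only by those primes. It is still true that $\nu_z$ has mean one and size $O(\log z)$, and that $\nu_z(qn)=\nu_z(n)$ for $q>z$. The proofs of Lemma \ref{thin}, Corollary \ref{thin2} and Propositions \ref{drop} and \ref{model} are unchanged. So is the proof of Theorem \ref{bilinear}.

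Second, we let $\E^*_{m\le Y}$ be the uniform average on $\cN_0\cap[1,Y]$. In Proposition \ref{sieve}, the proofs of \eqref{typeI} and \eqref{w1w} are unchanged. In the last step we take $d=1$, and the sieve gives
\[
\frac1Y\sum_{m\in\cN_0,\ m\le Y}a(m)\ll\frac{\E_{m\le Y}\nu_{w_1}a}{\sqrt{\theta\log Y}}+w_1^{-1/4}.
\]
This is the required bound.

Third, we replace \eqref{factor}. Let $d$ be a product of one or two primes in $(Q_0,Q_1]$ which are $1$ modulo $4$. The proportion of $\cN_0\cap[1,X]$ divisible by $d$ is $(1+o(1))/d$, uniformly. So the number of such primes dividing a random element of $\cN_0\cap[1,X]$ has mean tending to infinity, and its variance is negligible compared with the square of its mean. By Cauchy--Schwarz,
\[
b_{\cN_0}(X)=2\,\E^{\log}_{Q_0<q\le Q_1}\ch_{q\equiv1\,(4)}\,\E^*_{m\le X/q}b(qm)+o(1).
\]
The deduction from Theorem \ref{bilinear} now goes through, with the factor $\ch_{q\equiv1\,(4)}$ included in $F_Y$ and in $\beta_q$.

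\section{Reduction to the discrete case}

\begin{lem}\label{rounding}
Let $b$ have polynomial word growth with exponent $A$, and let $\e>0$. Then there is a discrete sequence $b'\colon\N\to[-1,1]$, with exponent $2A+1$, such that $\sup_n|b(n)-b'(n)|\le\e$.
\end{lem}
\begin{proof}
For each $j$, choose a map $\pi_j$ from the words of $b$ of length $2^j$ to a set of $O(2^{jA})$ such words, moving each word by at most $2^{-j}$. Choose $j_0$ with $2^{1-j_0}\le\e$, and put $\tau_{j_0}=\pi_{j_0}$. For $j\ge j_0$, define $\tau_{j+1}(u)$ by applying $\tau_j$ to each half of $\pi_{j+1}(u)$.

Then $\tau_j$ moves each word by at most $\e$. For $j_0\le i\le j$, cut $\tau_j(u)$ into consecutive pieces of length $2^i$. Each piece lies in the image of $\tau_i$, which has $O(2^{iA})$ elements. Let $b'$ be a pointwise limit of a subsequence of the words $\tau_j(b(1),\dots,b(2^j))$. It has the same two properties. A word of $b'$ of length $k\le2^i$ is determined by two consecutive pieces of length $2^i$ and a starting position. Taking $i\ge j_0$ minimal, we find $O_\e(k^{2A+1})$ words.
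\end{proof}

\begin{thebibliography}{MRTTZ23}

\bibitem[Ber71]{Berg} K. Berg, \emph{Quasi-disjointness in ergodic theory}, Trans. Amer. Math. Soc. 162 (1971).

\bibitem[Bou88]{Bou} J. Bourgain, \emph{An approach to pointwise ergodic theorems}, Lecture Notes in Math. 1317, Springer, 1988.

\bibitem[FKR24]{FKR} G. Forni, A. Kanigowski and M. Radziwi\l\l, \emph{Horocycle flows at product of two primes}, arXiv:2409.16687.

\bibitem[FKL20]{FKL} K. Fr\c{a}czek, A. Kanigowski and M. Lema\'nczyk, \emph{Prime number theorem for regular Toeplitz subshifts}, arXiv:2004.10418.

\bibitem[FH18]{FH} N. Frantzikinakis and B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. 187 (2018).

\bibitem[FHK13]{FHK} N. Frantzikinakis, B. Host and B. Kra, \emph{The polynomial multidimensional Szemer\'edi theorem along shifted primes}, Israel J. Math. 194 (2013).

\bibitem[FI10]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.

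\bibitem[Fur73]{Fur} H. Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Lecture Notes in Math. 318, Springer, 1973.

\bibitem[GT08]{GT08} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008).

\bibitem[GT10]{GT10} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem[GT12]{GT12} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).

\bibitem[GTZ12]{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem[Jen97]{Jen} E. Jenvey, \emph{Strong stationarity and de Finetti's theorem}, J. Anal. Math. 73 (1997).

\bibitem[KLR24]{KLR} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, \emph{Prime number theorem for analytic skew products}, Ann. of Math. 199 (2024).

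\bibitem[KR25]{KR} A. Kanigowski and M. Radziwi\l\l, \emph{Density of orbits of horocycle flows at sub-quadratic polynomial times}, arXiv:2510.21964.

\bibitem[Mar77]{Mar} B. Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977).

\bibitem[MRTTZ23]{MRTTZ} K. Matom\"aki, M. Radziwi\l\l, T. Tao, J. Ter\"av\"ainen and T. Ziegler, \emph{Higher uniformity of bounded multiplicative functions in short intervals on average}, Ann. of Math. 197 (2023).

\bibitem[McA18]{McA} T. McAdam, \emph{Almost-primes in horospherical flows on the space of lattices}, arXiv:1802.08764.

\bibitem[McN21]{McN} R. McNamara, \emph{Sarnak's conjecture for sequences of almost quadratic word growth}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem[MT07]{MT} F. McSherry and K. Talwar, \emph{Mechanism design via differential privacy}, Proc. 48th IEEE FOCS, 2007.

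\bibitem[MRR20]{MRR} J. Moreira, F. K. Richter and D. Robertson, \emph{Disjointness for measurably distal group actions and applications}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[Rat91]{Rat} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[SU15]{SU} P. Sarnak and A. Ubis, \emph{The horocycle flow at prime times}, J. Math. Pures Appl. 103 (2015).

\bibitem[Str23]{Str} L. Streck, \emph{Non-concentration of primes in $\Gamma\backslash\mathrm{PSL}_2(\R)$}, preprint, 2023.

\bibitem[Tao16]{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

\end{thebibliography}
\end{document}
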